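\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\title[Compact ancient solutions on K\"ahler surfaces]{Classification of compact ancient solutions of K\"ahler-Ricci flow in complex dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
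We classify all ancient solutions of K\"ahler-Ricci flow with nonnegative bisectional curvature on compact complex surfaces. No noncollapsing, symmetry or asymptotic condition is assumed. Apart from quotients of products of one-dimensional solutions, they form a single three-parameter family of toric solutions on $\CP^2$.
\end{abstract}

\maketitle

\section{Introduction}

Most classification theorems for ancient Ricci flows assume that the flow is $\kappa$-noncollapsed. This is so for the three-dimensional results of Brendle \cite{Br2} and Brendle-Daskalopoulos-Sesum \cite{BDS}. In the K\"ahler case, Deng-Zhu \cite{DZ} proved that compact $\kappa$-noncollapsed ancient solutions with nonnegative bisectional curvature are locally Hermitian symmetric, and Y. Li \cite{Li} extended this to complete solutions. Collapsed solutions are much less rigid. For example, there are families of positively curved steady solitons on $\C^n$, found by Apostolov-Cifarelli \cite{AC} for $n=2$ and by Chan-Conlon-Lai \cite{CCL} for all $n\ge2$.

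In complex dimension one, Daskalopoulos-Hamilton-Sesum \cite{DHS} removed the noncollapsing condition: an ancient solution on $\CP^1$ is either round or the King-Rosenau solution. In this paper, we do the same in complex dimension two. Let $[z_0:z_1:z_2]$ be homogeneous coordinates on $\CP^2$, let $Z_j=z_j\partial/\partial z_j$, and let $\mathbb T$ be the compact diagonal torus.

\begin{theo}\label{main}
For every $a=(a_0,a_1,a_2)\in[0,\infty)^3$, there is a $\mathbb T$-invariant maximal solution $g_a(t)$, $t\in(-\infty,0)$, of K\"ahler-Ricci flow on $\CP^2$ with nonnegative bisectional curvature such that
\begin{align}\label{limit}
\lim_{t\to-\infty}g_a(t)^{-1}=\sum_{j=0}^2a_j\,Z_j\otimes\overline{Z_j}\quad\text{on }\{z_0z_1z_2\neq0\}.
\end{align}
It is unique up to a diagonal automorphism. Up to a biholomorphism and a translation of time, every ancient solution on $\CP^2$ with nonnegative bisectional curvature is $g_a(t)$ for exactly one triple $a_0\ge a_1\ge a_2\ge0$.
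\end{theo}

The solution $g_0$ is the Fubini-Study flow, and $g_{(a_0,0,0)}$ is $U(2)$-invariant. Parabolic rescaling multiplies $a$ by a constant. By \cite{DZ}, all the solutions with $a\ne0$ are collapsed.

By the generalized Frankel conjecture, proved by Mok \cite{M}, a compact K\"ahler surface with nonnegative bisectional curvature is either $\CP^2$ or is covered by an isometric product of two factors, each of which is a flat $\C$ or a $\CP^1$. Such a splitting is preserved by the flow. Thus Theorem \ref{main} and \cite{DHS} give the complete list.

\begin{cor}\label{all}
Let $(M,g(t))$ be an ancient solution of K\"ahler-Ricci flow with nonnegative bisectional curvature on a compact complex surface. Then either it is one of the solutions $g_a(t)$, or its universal cover is a product of two factors, each of which is a flat plane, a shrinking round sphere or a King-Rosenau solution.
\end{cor}

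By a theorem of Li-Ni \cite{LN}, it suffices to assume that the orthogonal bisectional curvature is nonnegative. On K\"ahler surfaces this is the same as nonnegative isotropic curvature. The main step in the proof of Theorem \ref{main} is the following symmetry theorem.

\begin{theo}\label{toric}
Every ancient solution of K\"ahler-Ricci flow on $\CP^2$ with nonnegative bisectional curvature is invariant under a two-dimensional torus of automorphisms.
\end{theo}

Our starting point is that, on a surface, the $(2,0)$-part of the Hessian of a solution of the heat equation satisfies a maximum principle (cf. Lemma \ref{hessian}). Applied to the Ricci potential, it determines the backward limits of the flow even when they collapse (cf. Proposition \ref{structure}). Combined with H\"ormander's estimate, it shows that the symmetries of a single backward limit come from symmetries of the flow, with no rate of convergence needed (cf. Proposition \ref{lift}). The idea of producing Killing fields from approximate ones is due to Brendle \cite{Br1,Br2}, and was used by Lai \cite{La} in a collapsed setting. Once Theorem \ref{toric} is known, the same maximum principle gives the asymptotics of the symplectic potential (cf. Lemma \ref{asymptotics}). Theorem \ref{main} then follows from Propositions \ref{unique} and \ref{exist}.

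The dimension is used in Lemma \ref{hessian} and in the topological arguments of Section 3. We do not treat higher dimensions.

\section{Backward limits}

We write the flow as $\partial_tg_{i\bar j}=-R_{i\bar j}$. We put $R=g^{i\bar j}R_{i\bar j}$, $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, and $|\nabla h|^2=g^{i\bar j}h_ih_{\bar j}$ for real $h$. The $(2,0)$-part of the Hessian is denoted by $\nabla\nabla h$.

\begin{defi}
A real function $\theta$ is called a Killing potential if $\nabla\nabla\theta=0$, that is, if $J\nabla\theta$ is a Killing field.
\end{defi}

From now on, $g(t)$ is an ancient solution on $M=\CP^2$ with nonnegative bisectional curvature. In particular $|\Rm|\le CR$. We extend it to its maximal time, which preserves the curvature condition \cite{M}. We translate time so that $[\omega(t)]=\tau[\Ric]$, where $\tau=-t$. We only consider $\tau\ge1$. Constants may depend on the solution, but not on $\tau$. We recall two results.

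\begin{theo}\label{known}
{\rm(i) (Cao \cite{Ca})} For every $(1,0)$-vector $V$,
$$\partial_tR+2\re(V^i\nabla_iR)+R_{i\bar j}V^i\overline{V^j}\ge0.$$
In particular, $R$ is nondecreasing in $t$, and $R\le C$ for $\tau\ge1$.

{\rm(ii) (Cho-Li \cite{CL}, see also \cite{Li})} The sectional curvature of $g(t)$ is nonnegative.
\end{theo}

\begin{lem}\label{hessian}
The tangent bundle of $(M,g(t))$ is Nakano semipositive. If $\psi$ is a complex function such that $\heat\psi$ depends only on $t$, then $\varphi=\nabla\nabla\psi$ satisfies
\begin{align}\label{phi}
\heat|\varphi|^2\le-|\nabla\varphi|^2-|\overline\nabla\varphi|^2.
\end{align}
In particular, $|\varphi|$ is a subsolution of the heat equation.
\end{lem}

\begin{proof}
The form $R_{i\bar kj\bar l}S^{ij}\overline{S^{kl}}$ depends only on the symmetric part of $S$. Every symmetric $2$-tensor on $\C^2$ is a symmetric product of two vectors $v,w$, and then the form equals $R(v,\bar v,w,\bar w)\ge0$. This is Nakano semipositivity. The Hessian of $\psi$ solves the Lichnerowicz heat equation, whose $(2,0)$-part is
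$$\heat\varphi_{ij}=-R_{i\bar kj\bar l}\varphi_{kl}-\tfrac12(R_{i\bar k}\varphi_{kj}+R_{j\bar k}\varphi_{ik}).$$
In the evolution of $|\varphi|^2$, the Ricci terms cancel against the derivative of the metric. This gives (\ref{phi}), and Kato's inequality gives the last statement.
\end{proof}

The next lemma is a version of Perelman's estimate for the Ricci potential (cf. \cite{ST}).

\begin{lem}\label{potential}
There is a function $F\ge0$ on $M\times(-\infty,-1]$ such that
\begin{gather*}
\ddb F=\omega-\tau\Ric,\qquad \partial_tF=-\tau R,\qquad \heat F=-2,\\
|\nabla F|^2+\tau^2R\le2F,\qquad \min_MF\le C\tau.
\end{gather*}
\end{lem}

\begin{proof}
Solve the first equation at $t=-1$, and add a constant so that $E=|\nabla F|^2+\tau^2R-2F\le0$ at that time. Extend $F$ by the second equation. Since $\partial_t\Ric=\ddb R$, the first equation holds for all $t$, and its trace gives the third. By Theorem \ref{known},
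$$\partial_tE=\tau^2\partial_tR-2\tau\langle\nabla R,\nabla F\rangle+\Ric(\nabla F,\nabla F)\ge0.$$
Hence $E\le0$ for $t\le-1$. Finally, $\min_M(F+2t)$ is nondecreasing in $t$.
\end{proof}

Put $g_\tau=\tau^{-1}g(-\tau)$ and $f=F/\tau$. Let $p=p_\tau$ be a minimum point of $f$. With respect to $g_\tau$, we have
\begin{align}\label{normalized}
\Ric+\ddb f=\omega_\tau,\qquad |\nabla f|^2+R\le2f,\qquad f(p)\le C.
\end{align}
Also $0\le\tau\partial_\tau F\le2F$. Consider a backward parabolic ball of radius $c(1+f)^{-1/2}$ in the rescaled flow. On it, $f$ changes by a bounded amount and $|\Rm|\le C(1+f)$. We apply interior estimates on such balls after lifting by the exponential map, so no injectivity radius bound is needed. In particular, all derivatives of $\Rm$ and $f$ are bounded by polynomials in $f$. We write $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$.

\begin{lem}\label{barrier}
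Let $v$ be a subsolution of the heat equation on $M\times[-T,-1]$ with $v\le e^{f/3}$ at $t=-T$. Then $v\le3\exp\big(F/(T+2\tau)\big)$.
\end{lem}

\begin{proof}
Let $b=\frac{3T}{T+2\tau}\exp\frac F{T+2\tau}$. Then $b=e^{f/3}$ at $t=-T$, and
$$\heat b=(T+2\tau)^{-2}(2F-|\nabla F|^2)\,b\ge0.$$
The lemma follows from the maximum principle.
\end{proof}

Let $m=m_\tau$ be the probability measure proportional to $e^{-f/2}dv$.

\begin{lem}\label{hormander}
Let $s$ be a complex function or a $(1,0)$-vector field on $(M,g_\tau)$, and let $s_0$ be its $L^2(m)$-projection to the holomorphic ones. Then
\begin{align}\label{L2}
\int|s-s_0|^2dm\le2\int|\bar\partial s|^2dm.
\end{align}
Moreover, $m(B(p,1))\ge c$ and $f\ge c\,d(p,\cdot)-C$ on $(M,g_\tau)$.
\end{lem}

\begin{proof}
The measure $m$ defines a metric on $K_M^{-1}$ with curvature $\frac12(\Ric+\omega_\tau)\ge\frac12\omega_\tau$. In view of Lemma \ref{hessian}, (\ref{L2}) is the H\"ormander-Nakano estimate \cite{De} for $K_M^{-1}$ and for $TM\otimes K_M^{-1}$.

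Let $r_0$ be a median of $d=d(p,\cdot)$. The Poincar\'e inequality (\ref{L2}) implies $m\{|d-r_0|\ge r\}\le Ce^{-cr}$ (cf. \cite{GM}). We have $f\ge0$ on $M$ and $f\le C$ on $B(p,1)$. So volume comparison gives
$$\tfrac12\le C(1+r_0)^4\,m(B(p,1))\le C(1+r_0)^4e^{-cr_0}.$$
Thus $r_0\le C$ and $m(B(p,1))\ge c$. Since $f\le2f(x)+C$ on $B(x,1)$, we get
$$c(1+d(x))^{-4}e^{-f(x)}\le m(B(x,1))\le Ce^{-c\,d(x)}.$$
This is the last assertion.
\end{proof}

Now we introduce backward limits. Since they may be collapsed, we use the construction of Fukaya \cite{Fu} (see also \cite[Section 5]{Lo}). Let $\tau_i\to\infty$. Cover $(M,g_{\tau_i},p)$ by small balls, and pull back $(g_{\tau_i},J,f)$ to Euclidean balls by the exponential maps. We call these Euclidean balls charts. A transition map is a local diffeomorphism between charts which commutes with the projections to $M$. After passing to a subsequence, the data on each chart converge smoothly. The limits of transition maps form a pseudogroup $\Gamma$ of holomorphic isometries preserving $f$.

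\begin{defi}
The limit charts together with $\Gamma$ are called a backward limit $M_\infty$. A tensor on the limit charts is called invariant if it is preserved by $\Gamma$.
\end{defi}

The orbit space of $\Gamma$ is the pointed Gromov-Hausdorff limit. It is connected, geodesics can be continued forever from chart to chart, and $f$ is proper by Lemma \ref{hormander}. If $M_\infty$ is flat, we may use one chart whose radius tends to infinity. Then $\Gamma$ is a closed group of motions of $\C^2$.

Every invariant tensor is a smooth limit, on charts, of tensors on $M$. Indeed, one transplants it by choosing a preimage of each point, and then mollifies by the exponential map at a scale which tends to zero slowly. We say that it has polynomial growth if it and its derivatives are bounded by polynomials in $f$. In this case we cut off the approximations on $\{L_i\le f\le2L_i\}$, where $L_i\to\infty$ slowly. By Lemma \ref{hormander} and volume comparison, the resulting errors tend to zero in $L^2(m)$.

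\begin{prop}\label{structure}
There is a number $k\in\{0,1,2\}$, depending only on the solution, with the following properties. If $k=0$, then $g(t)$ is the Fubini-Study flow. If $k\ge1$, then every backward limit is locally a product $\Sigma\times\C^k$, with flat unitary coordinates $w_j$ on $\C^k$, and
\begin{align}\label{split}
f=f_\Sigma+f_E,\qquad f_E=2\sum_{j=1}^k(\re w_j)^2.
\end{align}
The functions $f_\Sigma$ and $f_E$ are invariant. If $k=2$, then $f_\Sigma$ is constant. If $k=1$, then $(\Sigma,f_\Sigma)$ is a shrinking soliton, and either $\Sigma$ is flat, or $R\ge c>0$ and $f_\Sigma$ is bounded.
\end{prop}

\begin{proof}
Let $\nu_\tau$ be the probability measures which solve the conjugate heat equation and start from the normalized volume at $\tau=1$. By Lemma \ref{barrier} and duality, $\int e^{f/3}d\nu_\tau\le C$. Let $\varphi=\nabla\nabla F$. Its norm equals the norm of $\nabla\nabla f$ with respect to $g_\tau$. Hence $I(\tau)=\int|\varphi|^2d\nu_\tau$ is bounded. By (\ref{phi}), it increases to a limit $k$, and
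\begin{align}\label{finite}
\int_1^\infty\int_M(|\nabla\varphi|^2+|\overline\nabla\varphi|^2)\,d\nu_\tau\,d\tau<\infty.
\end{align}
If $k=0$, then $\varphi\equiv0$. So $g(t)$ is a shrinking K\"ahler-Ricci soliton on $\CP^2$, and it is Fubini-Study by \cite{TZ}. Assume $k>0$.

\begin{claim}
On every backward limit, $\nabla\nabla f$ is parallel and $|\nabla\nabla f|^2=k$.
\end{claim}

At time $-\tau/2$, some small rescaled ball at bounded distance from $p$ carries a definite amount of $\nu$. Apply the parabolic Harnack inequality along a chain of charts, and use volume comparison. It follows that, during $[-2\tau,-\tau]$, every $g_\tau$-ball of fixed radius at bounded distance from $p$ has $\nu$-measure bounded below. If $\nabla\nabla f$ were not parallel in the limit, the derivative estimates would show that each interval $[\tau_i,2\tau_i]$ contributes a definite amount to (\ref{finite}). This is impossible. The constant $|\nabla\nabla f|^2$ equals $\lim I(\tau_i)$, since $\int e^{f/3}d\nu_\tau\le C$. The claim is proved.

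The kernel of $\nabla\nabla f$ and its orthogonal complement $E$ are parallel. So the charts split locally, and $f$ splits as a sum by (\ref{normalized}). The factor tangent to $E$ carries a parallel nondegenerate $(2,0)$-tensor. Hence it is Ricci flat, and so flat. On it, in suitable unitary coordinates,
$$f=\sum_j\big(|w_j|^2+s_j\re w_j^2\big)+\text{an affine function},\qquad s_j>0.$$
Since $f\ge0$ along complete geodesics, we have $s_j\le1$, and there is no linear term in $\im w_j$ when $s_j=1$. We remove the other linear terms by a translation. If some $s_j<1$, then $\sum_{s_j<1}s_jw_j^2$ is a nonconstant invariant holomorphic function of polynomial growth. Its approximations violate (\ref{L2}). Thus all $s_j=1$, the complex rank of $E$ is $k$, and (\ref{split}) holds.

If $k=1$, then $\nabla\nabla f_\Sigma=0$ and $\Delta f_\Sigma=1-R$. The soliton identities say that $Re^{-f_\Sigma}$ and $R+|\nabla f_\Sigma|^2-f_\Sigma$ are constant. Since $f_\Sigma\ge0$, the last assertion follows.
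\end{proof}

\begin{lem}\label{volume}
Let $V(\tau)=\int_Me^{-f}dv_{g(-\tau)}$. Then $V(\tau)=\tau^{2-k/2+o(1)}$.
\end{lem}

\begin{proof}
This is clear for $k=0$, so let $k\ge1$. We use $g_\tau$, and take means and covariances with respect to $V^{-1}e^{-f}dv_{g(-\tau)}$. Put $H=|\nabla f|^2+R-f$. Then $\Delta_ff=2-f-H$, so
$$2-\overline R=\overline{|\nabla f|^2}={\rm Cov}(f,f+H).$$
Since $\tau\partial_\tau f=R-f$ and $\tau\partial_\tau dv_{g(-\tau)}=R\,dv_{g(-\tau)}$, we obtain
$$\tau\partial_\tau\log V=\bar f,\qquad \tau\partial_\tau\bar f=2-\bar f-{\rm Cov}(f,H).$$
On any backward limit, $H-f_E$ is constant, $\Delta_fH=k-2f_E$ and $\langle\nabla f,\nabla H\rangle=2f_E$. Along the corresponding sequence, the identity $\overline{\Delta_fH}=0$ therefore shows that $\overline{\langle\nabla f,\nabla H\rangle}\to k$. Moreover,
$$2\,{\rm Cov}(f,H)=-\overline{f\Delta_fH}+o(1)=\overline{\langle\nabla f,\nabla H\rangle}+o(1).$$
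Hence ${\rm Cov}(f,H)\to k/2$ as $\tau\to\infty$, and so $\bar f\to2-k/2$.
\end{proof}

\section{Proof of Theorem \ref{toric}}

In this section we assume $k\ge1$. Let $K$ be the identity component of the isometry group of $g(-1)$, and let $\mathfrak k$ be its Lie algebra. The group $K$ acts holomorphically. It preserves every $g(t)$ by backward uniqueness \cite{Ko}, and hence it preserves $f$.

Fix a Fubini-Study metric, with normalized volume $dv_{FS}$. Put
\begin{align}\label{Lambda}
\Lambda=\log\frac{\omega(-\tau)^2}{\omega(-1)^2}=\int_1^\tau R(\cdot,-\sigma)\,d\sigma.
\end{align}
By Jensen's inequality, $\int\Lambda\,dv_{FS}\le2\log\tau+C$. By Lemma \ref{potential} and integration by parts, $\Lambda\ge\int_1^\tau f(\cdot,-\sigma)\,\sigma^{-1}d\sigma-C$. So there is a sequence $\tau_i\to\infty$ along which $\int f\,dv_{FS}\le C$. We call a backward limit along such a sequence good.

\begin{prop}\label{lift}
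Let $M_\infty$ be a good backward limit. Let $\mathcal V$ be a finite-dimensional space of invariant Killing potentials of polynomial growth on $M_\infty$. Suppose that, at every point, the vectors $(\nabla^{1,0}\theta,\Delta\theta)\in\C^3$, $\theta\in\mathcal V$, span a complex subspace of dimension at least $d$. Then $\dim K\ge d$.
\end{prop}

\begin{proof}
For $\theta\in\mathcal V\otimes\C$, choose approximations $\theta_i$ on $(M,g_{\tau_i})$ which depend linearly on $\theta$. Then $\bar\partial\nabla^{1,0}\theta_i\to0$ in $L^2(m)$. Let $Y_i=Y_i(\theta)$ be the projection of $\nabla^{1,0}\theta_i$ to the holomorphic vector fields. Write $Y_i=\nabla^{1,0}\eta_i$, where $\eta_i$ has the same mean as $\theta_i$. Using (\ref{L2}) twice, we see that $Y_i-\nabla^{1,0}\theta_i$ and $\eta_i-\theta_i$ tend to zero in $L^2(m)$.

By Lemma \ref{hormander}, a ball of radius $c(1+f)^{-1/2}$ has $m$-measure at least $c(1+f)^{-N}e^{-f/2}$ for some $N$. Apply the mean value inequality and elliptic estimates to the equations $\bar\partial Y_i=0$ and $\Delta\eta_i={\rm div}\,Y_i$. They bound each derivative of $\eta_i$ by $e^{f/4}$ times a polynomial in $f$. Hence $\eta_i\to\theta$ smoothly on charts, and
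\begin{align}\label{small}
|\nabla\nabla\eta_i|\le\varepsilon_i|\theta|\,e^{f/3}\quad\text{on }(M,g_{\tau_i}),\qquad\varepsilon_i\to0.
\end{align}
Here $|\theta|$ is a fixed norm on $\mathcal V\otimes\C$.

For a holomorphic vector field $Y$, let $\eta_Y(t)$ be its potential with respect to $g(t)$. Since $\partial_t(g_{i\bar j}Y^i)=\partial_{\bar j}\,{\rm div}\,Y$, the function $\heat\eta_Y$ depends only on $t$. Also $|\nabla\nabla\eta_Y|$ does not change when the metric is rescaled. By (\ref{small}) and Lemmas \ref{hessian} and \ref{barrier},
\begin{align}\label{small2}
|\nabla\nabla\eta_{Y_i}|\le C\varepsilon_i|\theta|\quad\text{on }(M,g(-1)).
\end{align}

We next bound $Y_i$ from below in a fixed norm $\|\cdot\|$. For every holomorphic $Y$,
$$\int_M\big(|Y|_{g_\tau}+|{\rm div}_{g_\tau}Y|\big)\,dv_{FS}\le C\|Y\|.$$
For the first term, this holds because $[\omega_\tau]$ is fixed. For the second, note that ${\rm div}_{g_\tau}Y={\rm div}_{g_1}Y+Y(\Lambda)$. Since $\ddb\Lambda\le\Ric(g_1)$, the form $d\Lambda$ is bounded in $L^1$ of the fixed metric.

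Apply this inequality to a basis of holomorphic fields. As the sequence is good, we find points $y_i$ with $f(y_i)\le C$ at which $|Y|_{g_{\tau_i}}+|{\rm div}_{g_{\tau_i}}Y|\le C\|Y\|$ for all $Y$. We may assume that lifts of $y_i$ converge to a point $y$ in a chart. Choose a $d$-dimensional subspace $\mathcal V'\subset\mathcal V\otimes\C$ on which $\theta\mapsto(\nabla^{1,0}\theta,\Delta\theta)(y)$ is injective. Then $\|Y_i(\theta)\|\ge c|\theta|$ on $\mathcal V'$ for large $i$.

By (\ref{small2}), the spaces $Y_i(\mathcal V')$ subconverge to a $d$-dimensional complex space of holomorphic fields $Y$ with $\nabla\nabla\eta_Y=0$ at $t=-1$. For such $Y$, both $\re\eta_Y$ and $\im\eta_Y$ are Killing potentials. So this space lies in $\mathfrak k\otimes\C$.
\end{proof}

The functions $\re w_j$ are Killing potentials on charts, but they need not be invariant a priori. The next lemma uses that $M$ is a manifold and not an orbifold.

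\begin{lem}\label{first}
On every backward limit, the coordinates $w_j$ can be chosen so that $\re w_1$ is invariant.
\end{lem}

\begin{proof}
Suppose $k=2$. Then $\Gamma$ is a group of holomorphic motions of $\C^2$ preserving $|\re w|^2$. So its linear parts lie in the real orthogonal group $O(2)$. An element whose linear part is a nontrivial rotation has a nondegenerate fixed point. The transition maps converging to it then have fixed points too. But a transition map with a fixed point is the identity, which is a contradiction. Hence the group of linear parts is trivial or is generated by one reflection, and it fixes a nonzero real vector.

Suppose $k=1$. We need to show that the parallel line field $\mathcal D$ spanned by $\partial/\partial\im w_1$ is orientable. We use an argument of Synge type. If $\mathcal D$ is not orientable, then $(M,g_{\tau_i})$ contains loops of length at most $C_0$, at bounded distance from $p$, which reverse an approximating line field $\mathcal D_i$.

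Let $\varrho=f-\min f$ if $\Sigma$ is flat, and $\varrho=f_E$ otherwise. Then $\varrho$ is convex and proper. Take approximations $\varrho_i$, and let $\Omega_i$ be the region $\{\varrho_i\le L\}$ near $p$, where $L$ is large. In bounded time, the flow of $-\nabla\varrho_i$ carries $\Omega_i$ into $\{\varrho_i\le1\}$. It multiplies lengths by at most $1+\varepsilon_i$, where $0<\varepsilon_i\to0$. Let $\chi$ be a cutoff function with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Among the reversing loops in $\Omega_i$, take a shortest one $\gamma_i$ for the metric
$$(1+2\varepsilon_i\chi(\varrho_i))^2g_{\tau_i}.$$
Its length is at most $2C_0$. If $\gamma_i$ met $\partial\Omega_i$, it would lie in $\{\varrho_i\ge2\}$, and the flow would shorten it. Therefore $\gamma_i$ is a stable closed geodesic.

The field $J\dot\gamma_i$ is periodic, normal and almost parallel. By the second variation formula, the average of the holomorphic sectional curvature of $\dot\gamma_i$ tends to zero. The average of ${\rm Hess}f(\dot\gamma_i,\dot\gamma_i)$ also tends to zero, since $f\circ\gamma_i$ is periodic. We use the first fact if $R\ge c$, and the second if $\Sigma$ is flat. In both cases, the $\Sigma$-component of $\dot\gamma_i$ tends to zero at some point of $\gamma_i$. Parallel transport around $\gamma_i$ fixes $\dot\gamma_i$. On the other hand, it converges to $-1$ on $E=\mathcal D\oplus J\mathcal D$. This is a contradiction.
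\end{proof}

Conversely, we pass Killing fields of $g(t)$ to the limit. On $(M,g_\tau)$, we normalize the potential of $Y\in\mathfrak k$ by $\Delta_f\theta=-\theta$, which is possible by (\ref{normalized}). Put $\|Y\|_\tau=\sup_{B(p,1)}|Y|_{g_\tau}$.

\begin{lem}\label{killing}
If $Y_i\in\mathfrak k$ and $\|Y_i\|_{\tau_i}=1$, then their potentials subconverge to a nonconstant invariant Killing potential $\theta$ of polynomial growth. If $k=2$, then $\theta$ is a linear function of $\re w$, and consequently $\dim K\le2$. If $k=1$, then $\theta=c\,\re w_1+\theta_\Sigma$, where $\theta_\Sigma$ is the potential of a Killing field of $\Sigma$ preserving $f_\Sigma$.
\end{lem}

\begin{proof}
Along a minimizing geodesic from $p$, the Jacobi field $Y_i$ is a sum of two Jacobi fields with bounded initial data. One vanishes at $p$, and the other vanishes at a fixed small distance from $p$. By Theorem \ref{known}(ii) and Rauch's theorem,
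\begin{align}\label{linear}
|Y_i|\le C(1+d(p,\cdot)).
\end{align}
With Lemma \ref{hormander} and elliptic estimates, this gives the convergence and the growth. The limit field is holomorphic and preserves $f$. Hence it preserves $E$ and $f_E$, which proves the case $k=1$. If $k=2$, then $\Gamma$ acts cocompactly on $\{\re w=0\}$. So the limit field is bounded there, and it is a translation in $\im w$. As the limit preserves the norm on $\mathfrak k$, we get $\dim K\le2$.
\end{proof}

\begin{lem}\label{reduction}
Let $S\subset K$ be a circle. Suppose that, on a backward limit, suitable multiples of its potential converge to $\re w_1$.

{\rm(i)} If $k=2$, then $\re w_2$ is invariant.

{\rm(ii)} If $k=1$ and $f_\Sigma$ is constant, then the three first spherical harmonics of $\Sigma$ are invariant.

{\rm(iii)} If $k=1$ and $S$ acts freely off its fixed set, then $f_\Sigma$ is constant.
\end{lem}

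\begin{proof}
The circle acts linearly, with weights $0\le b_1\le b_2$ on suitable homogeneous coordinates, where $\gcd(b_1,b_2)=1$. Its exceptional orbits lie on the three coordinate lines. Their orders are $b_1$, $b_2$ and $b_2-b_1$, which are pairwise coprime. A level set of the potential contains at most one exceptional orbit from each line. A level set without fixed points meets at most two of the lines.

Let $N_i$ be the quotient of the zero level set by $S$, with the metric induced by $g_{\tau_i}$. It is connected, and its area is bounded since $[\omega_\tau]$ is fixed. On $\{f\le L\}$ and for large $i$, it is an oriented orbifold surface whose cone points have bounded, pairwise coprime orders. Its local covers converge smoothly to $\Sigma$ if $k=1$, and to the $w_2$-plane if $k=2$.

(i) Consider a component of $N_i\cap\{f\le L\}$, where $L$ is large. It has bounded area and a nonempty boundary of bounded length. Its curvature and the geodesic curvature of its boundary tend to zero. By the Gauss-Bonnet theorem, its orbifold Euler characteristic is zero for large $i$. It cannot be a disc with two cone points of order two, so it is an annulus. The line field approximating $\partial/\partial\re w_2$ is transverse to the boundary, and hence is orientable. An element of $\Gamma$ with nontrivial linear part would give a loop in $N_i\cap\{f\le L\}$ which reverses this line field. So there is no such element.

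(ii) Now $N_i$ is closed, and its curvature converges uniformly to a positive constant. So it is a sphere with at most two cone points, of orders $n_1\ge n_2\ge1$. Let $A$ be the area of the round sphere with the limit curvature. The Gauss-Bonnet theorem and Bishop's inequality give
$$\tfrac A2\big(n_1^{-1}+n_2^{-1}\big)+o(1)={\rm Area}(N_i)\le An_1^{-1}+o(1).$$
Hence $n_1=n_2$, and so both equal $1$. Thus $N_i$ converges smoothly to the round sphere. Its spherical harmonics give invariant functions on $\{\re w_1=0\}$. We extend them to be constant along $\nabla\re w_1$.

(iii) In this case $N_i$ is smooth. Suppose that $\Sigma$ is flat. Then $f$ is strictly convex on $N_i\cap\{f\le L\}$, and this set is an almost flat disc of area comparable to $L$. This contradicts the area bound for large $L$. So $N_i$ is a sphere with curvature between two positive constants. By Klingenberg's injectivity radius estimate, it subconverges smoothly to a soliton on $S^2$. Such a soliton is round \cite{Ha}, so $f_\Sigma$ is constant.
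\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
The case $k=0$ is clear. Let $k\ge1$, and fix a good backward limit. By Lemma \ref{first} and Proposition \ref{lift}, $K$ is nontrivial. Suppose that $K$ has rank one.

We first show that $K$ is a circle. For $k=2$, this follows from $\dim K\le2$. For $k=1$, the line field $\mathcal D$ is a simple eigenline of $\re\nabla\nabla f$. Let $e_i$ be the corresponding oriented unit eigenvector on $(M,g_{\tau_i})$. Then $\re w_1$ is approximated by a constant multiple of $df(Je_i)$, cut off by a function of $f$. These approximations are $K$-invariant. So the proof of Proposition \ref{lift} gives a nonzero $K$-invariant element of $\mathfrak k\otimes\C$. Hence $K$ is not semisimple, and it is a circle.

Note that a nonconstant Killing potential on a real surface has nonzero Laplacian at its critical points. Let $\theta$ be the limit of the potential of $K$ given by Lemma \ref{killing}. If $\theta$ is not a multiple of $\re w_1$, then these two functions satisfy the hypothesis of Proposition \ref{lift} with $d=2$. If $\theta$ is a multiple of $\re w_1$, we obtain a second potential as follows. We take $\re w_2$ if $k=2$. If $k=1$, we take $f_\Sigma$ when it is nonconstant, and a spherical harmonic otherwise. These are invariant by Proposition \ref{structure} and Lemma \ref{reduction}, and again $d=2$. In all cases $\dim K\ge2$, which is a contradiction. Hence $K$ has rank two.
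\end{proof}

\section{Proof of Theorem \ref{main}}

By Theorem \ref{toric}, we may assume that $g(t)$ is $\mathbb T$-invariant. Let $\ft=\R^3/\R(1,1,1)$ and $\ft^*=\{\mu\in\R^3:\sum\mu_j=0\}$. We identify $X\in\ft$ with $\sum X_jZ_j$. On the open orbit, put
$$x_j=\log|z_j|^2-\tfrac13\log|z_0z_1z_2|^2.$$
The metric is given by the form $G(X,X)=|X|^2_{g(t)}$ on $\ft$. Let $u=-\log\det G$, computed in the basis $Z_1,Z_2$, and let $\Phi=F+\tau u$. Then $\Ric=\ddb u$, $G=D^2_x\Phi$ and $\partial_t\Phi=-u$.

The moment map $\mu=D_x\Phi$ solves the heat equation on $M$. The components of $\mu/\tau$ are normalized potentials for $g_\tau$. The image of $\mu$ is the triangle
$$\tau P=\{\mu\in\ft^*:\ell_j=\mu_j+\tau\ge0,\ j=0,1,2\},$$
and $\mu$ pushes the volume forward to a constant multiple of $d\mu$. The symplectic potential $U(\mu,t)=\langle\mu,x\rangle-\Phi$ satisfies
\begin{align}\label{MA}
DU=x,\qquad D^2U=G^{-1},\qquad\partial_tU=\log\det D^2U=u.
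\end{align}
The function $U-\sum\ell_j\log\ell_j$ is smooth up to the boundary. So is $G$, and $G(Z_j,\cdot)=0$ on $\{\ell_j=0\}$ (cf. \cite{Gu,Ab}).

We collect some rough estimates for $\tau\ge2$. For $1\le\sigma\le\tau$, we have $R(\cdot,-\sigma)\le\min\{C,2\sigma^{-2}F(\cdot,-\tau)\}$. So (\ref{Lambda}) gives
\begin{align}\label{rough}
u=3\log\sum e^{x_j}-\Lambda+O(1),\qquad0\le\Lambda\le C\sqrt F\le C\tau.
\end{align}
It follows that $|U|\le C\tau^2$. Since $D_xu\in P$ and $\int e^{-u}dx=C\tau^2$, we have $u\ge-C\log\tau$. Together with (\ref{rough}), this gives $\int e^{u/2}d\mu=\int e^{-u/2}dx\le\tau^C$. Thus, for a larger $C$,
\begin{align}\label{tail}
{\rm Vol}_{g(t)}\{u>C\log\tau\}\le1,\qquad\int_{\tau P}(u-C\log\tau)_+^3\,d\mu\le1.
\end{align}

Every quadratic form on $\ft^*$ can be written uniquely as $Q(\mu)=\sum a_j\mu_j^2$. We let $B:\ft^*\to\ft$ be the symmetric map with $Q(\mu)=\langle B\mu,\mu\rangle$.

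\begin{lem}\label{asymptotics}
There is $a\in[0,\infty)^3$ such that, for $\tau\ge2$,
\begin{align}\label{asym}
|DU-B\mu|\le C(u_++\log\tau),\qquad|U-\tfrac12Q|\le C\tau\log\tau.
\end{align}
\end{lem}

\begin{proof}
The function $q_j=x_j-u/3$ solves the heat equation on $\{z_j\ne0\}$, and it tends to $-\infty$ along $\{z_j=0\}$. Fix a large number $\tau_1$, and put $T=\tau_1^{10}$ and $A=T^{2/3}$. Let $\psi_j$ solve the heat equation on $M\times[-T,-1]$ with
$$\psi_j=\log\Big(e^{q_j}+e^{-A}\sum_le^{q_l}\Big)\quad\text{at }t=-T.$$
Then $\psi_j\ge q_j$. The form $\rho_j=\frac13\Ric+\ddb\psi_j$ solves the Lichnerowicz heat equation and is initially nonnegative. Since the bisectional curvature is nonnegative, $\rho_j\ge0$ for all $t$.

Consider a point at $t=-T$. If $e^{q_j}\ge e^{-A}\sum e^{q_l}$ for all $j$, then $\sum\psi_j\le-u+C\le C\log T$. Otherwise, $\sum\psi_j\le C\sqrt F+C-A\le e^{f/3}$ by (\ref{rough}). So Lemma \ref{barrier} gives $\sum\psi_j\le C\log T$ on $[-\tau_1,-1]$. As $\sum q_j=-u$, we get
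\begin{align}\label{sandwich}
0\le\psi_j-q_j\le u+C\log\tau_1\quad\text{on }M\times[-\tau_1,-1].
\end{align}

Next, $|\psi_j|\le CT^{2/3}e^{f/3}$ at $t=-T$. Lemma \ref{barrier} and interior estimates give $|\nabla\nabla\psi_j|\le CT^{-1/3}(1+f)e^{f/4}$ at $t=-T/2$. By Lemmas \ref{hessian} and \ref{barrier}, $|\nabla\nabla\psi_j|\le CT^{-1/3}$ at $t=-\tau_1$. For a $\mathbb T$-invariant function, $\nabla\nabla\psi=G(D_\mu^2\psi)G$. Hence $\pm D^2_\mu\psi_j\le CT^{-1/3}D^2U$ at $t=-\tau_1$. Since $|U|\le C\tau_1^2$, there are $\beta_j\in\ft$ and $c_j\in\R$ such that
\begin{align}\label{affine}
|\psi_j-\langle\beta_j,\mu\rangle-c_j|\le C\tau_1^{-1}
\end{align}
at that time. By the maximum principle, (\ref{affine}) holds on $[-\tau_1,-1]$.

At $t=-1$, (\ref{sandwich}) shows that the affine functions in (\ref{affine}) are $O(\log\tau_1)$ on $P$. Define $B_{\tau_1}\mu=(\langle\beta_j,\mu\rangle)_j\in\ft$. Since $q_j-q_l=x_j-x_l$, we obtain
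$$|DU-B_{\tau_1}\mu|\le C(u_++\log\tau_1)\quad\text{for }t\in[-\tau_1,-1].$$
For $\tau_2\in[\tau_1,2\tau_1]$, we compare the two estimates at $t=-\tau_1$ and use (\ref{tail}). This gives $|B_{\tau_1}-B_{\tau_2}|\le C\tau_1^{-1}\log\tau_1$. Hence $B_{\tau_1}$ converges at this rate to a linear map $B$, and the first estimate in (\ref{asym}) holds. The map $B$ is symmetric, because it is an $L^1$-limit of rescaled gradients. By Morrey's inequality and (\ref{tail}), $U-\frac12Q$ has oscillation $O(\tau\log\tau)$. Moreover, $\Phi\ge\tau u\ge-C\tau\log\tau$, while $\Phi(0,t)\le C\tau$ because $\partial_\tau\Phi=u$ is bounded above at $x=0$. So $U(0,t)=-\min\Phi=O(\tau\log\tau)$, and the second estimate follows.

It remains to show that $a_j\ge0$. At $p_0=[1:0:0]$, we have $\partial_t(\psi_0-q_0)={\rm tr}\,\rho_0$. Therefore
$$\int_{-\tau_1}^{-1}{\rm tr}\,\rho_0(p_0,t)\,dt\le(\psi_0-q_0)(p_0,-1)\le C\log\tau_1.$$
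So $|\rho_0|(p_0,t)=o(1)$ at some $t\in[-\tau_1/2,-1]$, as $\tau_1\to\infty$. By (\ref{affine}) and interior estimates,
$$\rho_1-\rho_0=\ddb\langle\beta_1-\beta_0,\mu\rangle+o(1).$$
At $p_0$, in the direction of the $z_2$-axis, the forms $\ddb\mu_0$, $\ddb\mu_1$, $\ddb\mu_2$ have eigenvalues $-1,0,1$. Also $\langle\beta_1-\beta_0,\mu\rangle\to a_1\mu_1-a_0\mu_0$ as linear functions. Hence the eigenvalue of $\rho_1$ in this direction tends to $a_0$, and $a_0\ge0$. The same argument applies to $a_1$ and $a_2$.
\end{proof}

\begin{lem}\label{core}
The rank of $Q$ is $k$. If $k=1$, say $a_1=a_2=0$, then after a diagonal automorphism $g(t)$ is invariant under the group $U(2)$ acting on $(z_1,z_2)$. For $\alpha\in\ft^*$, we have
\begin{align}\label{bounded}
G(B\alpha,B\alpha)\le Q(\alpha).
\end{align}
For each $L$, the difference of the two sides tends to zero uniformly on $\{Q\le L\tau\}$ as $\tau\to\infty$. Finally, $g(t)$ satisfies (\ref{limit}).
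\end{lem}

\begin{proof}
Let $r$ be the rank of $Q$. Since $F=\langle\mu,DU\rangle-U-\tau u$, (\ref{asym}) and (\ref{tail}) give
\begin{align}\label{fQ}
f=Q/(2\tau)+O(\log\tau)\quad\text{off a set of volume at most }1.
\end{align}
By Lemma \ref{hormander} and volume comparison, the $g(t)$-volumes of the $g_\tau$-ball $B(p,1)$ and of $\{f\le C\log\tau\}$ are both $V(\tau)\tau^{o(1)}$. The volumes of $\{Q\le\tau\}$ and $\{Q\le C\tau\log\tau\}$ are $\tau^{2-r/2+o(1)}$. So $r=k$ by Lemma \ref{volume}. The case $k=0$ is now clear, and we assume $k\ge1$.

Take any backward limit. Let $X=B\alpha\ne0$ and $\theta=\langle X,\mu\rangle$. By Lemma \ref{killing}, there are $s_i>0$ such that $\theta/s_i$ subconverges to a nonconstant potential. In particular $|\theta|\le Cs_i$ on $B(p,1)$. This ball has volume $\tau_i^{2-k/2+o(1)}$, so (\ref{fQ}) forces $s_i\ge\tau_i^{1/2-o(1)}$.

The limits of $\ft$ give two linearly independent Killing fields, which are pointwise independent on a dense open set. On a small ball in this set, $u$ has bounded oscillation for large $i$. The image of the ball in $M$ has large $g(t)$-volume, so $u\le C\log\tau_i$ on it by (\ref{tail}). By (\ref{asym}), the pluriharmonic functions $\langle\alpha,x\rangle/s_i$ have the same limit there as $\theta/s_i$. So this limit is pluriharmonic, and by Lemma \ref{killing} it is a linear function of $\re w$. The derivatives of $\theta$ and $\langle\alpha,x\rangle$ along $X$ are $G(X,X)$ and $Q(\alpha)$. Hence $G(X,X)\to Q(\alpha)$ uniformly on each set $\{f\le L\}$.

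By (\ref{linear}), we now have $G(X,X)-Q(\alpha)\le o(1)e^{f/3}$ on $M$. Since $\heat|X|^2=-|\nabla X|^2$, Lemma \ref{barrier} gives (\ref{bounded}).

If $k=1$, we have just shown that the circle generated by $Z_0$ satisfies the hypothesis of Lemma \ref{reduction}. It acts freely off its fixed set. So $f_\Sigma$ is constant on every backward limit, and the spherical harmonics are invariant. On a good limit, Proposition \ref{lift} gives $\dim K\ge3$. The group $K$ contains $\mathbb T$, and $g(t)$ is not Fubini-Study. Hence, after a diagonal automorphism, $K$ is the group $U(2)$ of two of the coordinates. The exchange of these coordinates preserves $Q$, so they are $z_1,z_2$. Consequently,
\begin{align}\label{U2}
U=\ell_1\log\frac{\ell_1}{\ell_1+\ell_2}+\ell_2\log\frac{\ell_2}{\ell_1+\ell_2}+\widehat U(\mu_0,t),\qquad\widehat U''=|Z_0|^{-2}.
\end{align}

For both $k=1$ and $k=2$, the function $f_\Sigma$ is constant, and $Q/\tau$ converges to a positive definite quadratic form in $\re w$. Given $L$, we can thus choose $L'$ such that $Q>L\tau$ on $\{f=L'\}$ for large $\tau$. The set $\{Q\le L\tau\}$ is connected and contains $p$, so it lies in $\{f\le L'\}$. This proves the uniform convergence in (\ref{bounded}).

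At a fixed point of the open orbit, $u$ is bounded above, so $|B\mu|\le C\log\tau$. If $k=2$, it follows that $G^{-1}\to B$ there. If $k=1$, then $\ell_1/\ell_2=e^{x_1-x_2}$ is fixed. The first two terms in (\ref{U2}) then have Hessian $O(\tau^{-1})$, and $\widehat U''\to a_0$. This proves (\ref{limit}).
\end{proof}

For two families $U_0,U_1$ of symplectic potentials on $\tau P$, put
$$\mathcal A=\int_0^1\big((1-s)D^2U_0+sD^2U_1\big)^{-1}ds,\qquad\mathcal L=\partial_t-{\rm tr}(\mathcal AD^2\,\cdot\,).$$
Then $\log\det D^2U_1-\log\det D^2U_0={\rm tr}(\mathcal AD^2(U_1-U_0))$. By the convexity of the matrix inverse, $\mathcal A\le\frac12(G_0+G_1)$. So $\mathcal L$ involves only tangential space derivatives on each face of $\tau P$. The triangle shrinks as $t$ increases. Hence the maximum principle for $\mathcal L$ holds with no boundary condition, for functions which are smooth up to the boundary.

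If $Q$ has rank two, let $\xi=\mu$. If $Q=a_0\mu_0^2\ne0$, let $\xi=\mu_0$. In both cases, we use the Euclidean norm $|\xi|^2=Q$.

\begin{prop}\label{unique}
Two $\mathbb T$-invariant solutions with the same triple $a$ differ by a diagonal automorphism.
\end{prop}

\begin{proof}
If $a=0$, both solutions are Fubini-Study. Otherwise, by (\ref{U2}), we may assume that $v=U_1-U_0$ is a function of $(\xi,t)$. It satisfies $\mathcal Lv=0$. By Lemma \ref{core}, the coefficient matrix of $\mathcal L$ on functions of $\xi$ is at most the identity, and it tends to the identity uniformly on $\{|\xi|^2\le L\tau\}$. Put
$$N(\tau)=\inf_l\sup_{\tau P}\frac{|v(\cdot,-\tau)-l|}{\tau+|\xi|^2},$$
where $l$ runs over the affine functions of $\xi$. By (\ref{asym}), (\ref{tail}) and Morrey's inequality, $|v(\xi,t)-v(0,t)|\le C(\sqrt\tau+|\xi|)\log\tau$. Thus
\begin{align}\label{decay}
N(\tau)\le C\tau^{-1/2}\log\tau.
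\end{align}

\begin{claim}
There is a constant $C_1$ such that, for each $\lambda\ge2$, we have $N(\tau)\le C_1N(\lambda\tau)$ for all sufficiently large $\tau$.
\end{claim}

Let $T=\lambda\tau$. By linearity, we may assume that $|v|\le T+|\xi|^2$ at $t=-T$, and we need to show $N(\tau)\le C_1$. Since $\mathcal L(|\xi|^2+4t)\ge0$, we have $|v|\le5T+|\xi|^2$ for $t\ge-T$. Take any sequence $T\to\infty$. By the Krylov-Safonov estimate and the stability of viscosity solutions, $T^{-1}v(\sqrt T\xi,Tt)$ subconverges to a solution $h$ of the Euclidean heat equation on $\R^k\times(-1,0)$ with $|h|\le5+|\xi|^2$. Let $l$ be the first order Taylor polynomial of $h(\cdot,-1/\lambda)$ at the origin. Its coefficients are bounded, and $|h(\cdot,-1/\lambda)-l|\le C|\xi|^2$, with constants independent of $\lambda$. We scale back, using the convergence for $|\xi|^2\le T$ and the bound on $v$ for $|\xi|^2\ge T$. Then $v(\cdot,-\tau)$ is within $C|\xi|^2+o(T)$ of an affine function. The claim is proved.

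Choose $\lambda\ge C_1^4$. By the claim and (\ref{decay}), for large $\tau$ we have $N(\tau)\le\lambda^{j/4}N(\lambda^j\tau)\to0$ as $j\to\infty$. So $v$ is affine, and it is independent of $t$ since $\mathcal Lv=0$. Adding a linear function to $U$ is a translation in $x$, that is, a diagonal automorphism.
\end{proof}

\begin{prop}\label{exist}
Every $a\in[0,\infty)^3$ is the triple of a $\mathbb T$-invariant ancient solution with nonnegative bisectional curvature.
\end{prop}

\begin{proof}
We may assume that $Q$ has rank $r\ge1$. Let $U^T$ solve (\ref{MA}) for $t\in[-T,0)$ with
$$U^T=\sum\ell_j\log\ell_j+\tfrac12Q\quad\text{at }t=-T.$$
Up to an affine function, the initial potential is $\sum(\ell_j\log\ell_j+\frac12a_j\ell_j^2)$. So the initial metric is the K\"ahler quotient, at the level $\sum\ell_j=3T$, of a product of three rotationally symmetric planes. On the $j$-th plane, the moment map is $\ell_j$ and $|Z_j|^2=\ell_j/(1+a_j\ell_j)$. This function is concave and increasing. Hence the plane has nonnegative curvature, and $\ell_j$ is convex on it. By the Gauss equation and O'Neill's formula, the quotient has nonnegative sectional curvature. So the flow has nonnegative bisectional curvature. The inequality (\ref{bounded}) holds initially, and it is preserved since $\heat|X|^2\le0$.

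We compare $U^T$ with
$$\widetilde U=\sum\ell_j\log\ell_j+\tfrac12Q+\tau^{-1}q(\xi),$$
where $q$ is a quadratic form to be chosen. Write $Q+2q/\tau=\sum a_j(\tau)\mu_j^2$. This form is at least $Q/2$ when $\tau\ge\tau_0$, for some $\tau_0$. A direct computation gives
\begin{gather*}
e:=\log\det D^2\widetilde U-\partial_t\widetilde U=\log\Pi+3-\tau^{-2}q,\\
\Pi=\sum_l\ell_l\prod_{j\ne l}(1+a_j(\tau)\ell_j).
\end{gather*}
We have $3\tau\le\Pi\le C\tau^3$. Moreover, $\Pi=\tau^{r+1}\Pi_0(\xi/\tau,1/\tau)$, where $\Pi_0$ is a polynomial, $\Pi_0(0,0)>0$, and $\Pi_0(\cdot,0)$ does not depend on $q$. Let $q$ be the quadratic term in the Taylor series of $\log\Pi_0(\cdot,0)$. Let $l_t$ be the first order Taylor polynomial of $e(\cdot,t)$ at $\xi=0$. Then $e-l_t$ is $O(\tau^{-3}|\xi|^2(1+|\xi|))$ for $|\xi|\le c\tau$, and it is $O(\log\tau)$ elsewhere. Hence
$$|e-l_t|\le C\tau^{-5/4}(1+|\xi|^2/\tau)^2.$$

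Let $\mathcal L$ be the operator of the pair $\widetilde U,U^T$. On functions of $\xi$, its coefficient matrix is at most twice the identity. The function $v=U^T-\widetilde U-\int_{-T}^tl_s\,ds$ satisfies $\mathcal Lv=e-l_t$, and $v=-q/T$ at $t=-T$. For a small fixed $\varepsilon>0$, put
$$b_1=T^{-1}\big(|\xi|^2+8(T-\tau)\big),\qquad b_2=\tau^{-1/4}(1+\varepsilon|\xi|^2/\tau)^2.$$
Then $\mathcal Lb_1\ge0$ and $\mathcal Lb_2\ge b_2/(8\tau)$. By the maximum principle,
\begin{align}\label{uniform}
|v|\le C(b_1+b_2)\le C\tau^{7/4}\quad\text{for }\tau_0\le\tau\le T,
\end{align}
where $C$ is independent of $T$.

Subtract the fixed affine function $\int_{-T}^{-\tau_0}l_s\,ds$ from $U^T$. By (\ref{uniform}) and the Legendre transform, the K\"ahler potentials relative to the Fubini-Study flow are then bounded on compact subintervals of $(-\infty,-\tau_0]$, uniformly in $T$. Along K\"ahler-Ricci flow, a bound on the potential gives bounds on the metric and all its derivatives at later times \cite{GZ}. So a subsequence converges smoothly to an ancient solution with nonnegative bisectional curvature. Its symplectic potential is $\frac12Q+O(\tau^{7/4})$, up to affine functions. By (\ref{asym}), its triple is $a$.
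\end{proof}

We can now finish the proof of Theorem \ref{main}. By Theorem \ref{toric} and Lemmas \ref{asymptotics} and \ref{core}, every solution is isomorphic to a $\mathbb T$-invariant one which satisfies (\ref{limit}) for some $a\in[0,\infty)^3$. Propositions \ref{unique} and \ref{exist} give uniqueness and existence for each $a$. Finally, the maximal tori of $K$ are conjugate in $K$, and an automorphism normalizing $\mathbb T$ permutes the fields $Z_j$. Hence the solution determines $a$ up to order.

\begin{thebibliography}{99}

\bibitem{Ab} M. Abreu, \emph{K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998).

\bibitem{AC} V. Apostolov and C. Cifarelli, \emph{Hamiltonian $2$-forms and new explicit Calabi-Yau metrics and gradient steady K\"ahler-Ricci solitons on $\C^n$}, arXiv:2305.15626.

\bibitem{Br1} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013).

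\bibitem{Br2} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension $3$}, Acta Math. 225 (2020).

\bibitem{BDS} S. Brendle, P. Daskalopoulos and N. Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).

\bibitem{Ca} H.-D. Cao, \emph{On Harnack's inequalities for the K\"ahler-Ricci flow}, Invent. Math. 109 (1992).

\bibitem{CCL} P.-Y. Chan, R. J. Conlon and Y. Lai, \emph{A family of K\"ahler flying wing steady Ricci solitons}, arXiv:2403.04089.

\bibitem{CL} J. H. Cho and Y. Li, \emph{Ancient solutions to the Ricci flow with isotropic curvature conditions}, Math. Ann. 387 (2023).

\bibitem{DHS} P. Daskalopoulos, R. Hamilton and N. Sesum, \emph{Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. 91 (2012).

\bibitem{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

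\bibitem{DZ} Y. Deng and X. Zhu, \emph{A note on compact $\kappa$-solutions of K\"ahler-Ricci flow}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem{Fu} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988).

\bibitem{GM} M. Gromov and V. D. Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. 105 (1983).

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).

\bibitem{Gu} V. Guillemin, \emph{Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994).

\bibitem{Ha} R. Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. 71 (1988).

\bibitem{Ko} B. Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).

\bibitem{La} Y. Lai, \emph{$O(2)$-symmetry of 3D steady gradient Ricci solitons}, Geom. Topol. 29 (2025).

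\bibitem{LN} X. Li and L. Ni, \emph{K\"ahler-Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature}, arXiv:1903.02615.

\bibitem{Li} Y. Li, \emph{Ancient solutions to the K\"ahler Ricci flow}, arXiv:2008.06951.

\bibitem{Lo} J. Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. 339 (2007).

\bibitem{M} N. Mok, \emph{The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J. Differential Geom. 27 (1988).

\bibitem{ST} N. Sesum and G. Tian, \emph{Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).

\bibitem{TZ} G. Tian and X. Zhu, \emph{A new holomorphic invariant and uniqueness of K\"ahler-Ricci solitons}, Comment. Math. Helv. 77 (2002).

\end{thebibliography}

\end{document}
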